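# The diameter of a Weil–Petersson random hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the diameter of a Weil–Petersson random closed hyperbolic surface of genus $g$ up to an additive $o(1)$. It equals $\log(8g\log g)$ plus an explicit function of the systole. In particular, the minimal diameter in genus $g$ is at most $\log g+\log\log g+\log 8+o(1)$. The proof uses the scarcity of short geodesic loops to surround given points by many disjoint simple closed geodesics, and then resamples the twists along them.

## 1. Introduction

Let $\mathbb P_g$ be the Weil–Petersson probability measure on the moduli space $\mathcal M_g$. Comparing areas gives $\operatorname{diam}X\ge\log g-O(1)$ for every $X\in\mathcal M_g$.

**Previous results.** Mirzakhani [Mi13] proved that $\operatorname{diam}X\le 40\log g$ with high probability. An inequality of Magee [Ma20] turns spectral gaps into diameter bounds. It gives $(4+o(1))\log g$ from the gap of Wu–Xue [WX22] and Lipnowski–Wright [LW21], and $(2+o(1))\log g$ from the optimal gap of Anantharaman–Monk [AM25] and Hide–Macera–Thomas [HMT25]. To my knowledge this last bound is the best known, so the leading constant was undetermined.

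The minimal diameter in genus $g$ is $(1+o(1))\log g$, by Budzinski–Curien–Petri [BCP19]. The best known upper bound for it is $\log g+25\log\log g+O(1)$, by Mathien–Petri [MP26]. Both papers use random gluings of identical pairs of pants.

**New results.** Write $\operatorname{sys}X$ for the length of the shortest closed geodesic, and $\log^+=\max(\log,0)$.

**Theorem 1.** *As $g\to\infty$,*
$$\operatorname{diam}X-\log(8g\log g)-\log^+\frac{\pi}{4\arctan\sinh(\frac12\operatorname{sys}X)}\longrightarrow0$$
*in $\mathbb P_g$-probability.*

The systole term vanishes exactly when $\operatorname{sys}X\ge2\operatorname{arsinh}1$. The limit law of the systole, recalled in (I3) below, gives two immediate consequences.

**Corollary 2.** *The variable $\operatorname{diam}X-\log(8g\log g)$ converges in distribution to a variable $U\ge0$ with*
$$\mathbb P(U\le u)=\exp\Big(-\int_0^{2\operatorname{arsinh}\tan(\pi e^{-u}/4)}\frac{\cosh t-1}{t}\,dt\Big),\qquad u\ge0 .$$

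**Corollary 3.** $\displaystyle\min_{X\in\mathcal M_g}\operatorname{diam}X\le\log g+\log\log g+\log8+o(1)$.

Theorem 1 is a surface analogue of the theorem of Bollobás and Fernandez de la Vega [BF82] on random regular graphs.

**Method.** About $\mu=e^R/4g$ geodesic arcs of length at most $R$ join two typical points. We must show that there are none with probability about $e^{-\mu}$, even when this is as small as $g^{-2}$.

We start from the idea of Gilmore, Le Masson, Sahlsten and Thomas [GLST21]: a random surface has at most one short primitive loop at *every* point, and this gives uniform lattice point bounds. They used these bounds for eigenfunctions. We use them to surround any point by a nearly ideal polygon whose sides lie on distinct, disjoint, simple closed geodesics. Twisting along these geodesics preserves the Weil–Petersson measure, and gives each sector of directions its own independent random variable. This resampling is inspired by switching arguments for regular graphs, as in [BHY19].

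## 2. Inputs and good surfaces

Put $\Lambda=\log g$, with $g$ large. A quantity is *polylogarithmic* if it is $O(\Lambda^A)$ for some fixed $A$, and *negligible* if it is $O(\Lambda^{-A})$ for every $A$.

Let $G=\mathrm{PSL}_2(\mathbb R)$, $X=\Gamma\backslash\mathbb H$ and $M=\Gamma\backslash G=T^1X$. Give $M$ the Sasaki metric and the Liouville probability measure $\mathrm{vol}$. Write $|X|=4\pi(g-1)$ for the area of $X$, and $A(s)=2\pi(\cosh s-1)$ for the area of a disc of radius $s$.

We use the following known results.

**(I1)** [GLST21]; see also [MT22]. For some $c>0$, with probability tending to $1$, for every $z\in\mathbb H$ the elements of $\Gamma$ moving $z$ by at most $c\log g$ generate a cyclic (possibly trivial) group.

**(I2)** [Mi13]. With probability tending to $1$, the Cheeger constant satisfies $h(X)\ge1/20$. Also, for $f\ge0$,
$$\mathbb E_g\sum_{\gamma\text{ simple}}f(\ell(\gamma))\le C\int_0^\infty f(\ell)\,\ell e^\ell\,d\ell .$$
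This is Mirzakhani's integration formula combined with her volume bounds $V_{g,n}(\ell_1,\dots,\ell_n)\le e^{\sum\ell_i/2}V_{g,n}$ and $V_{g-1,2}+\sum_iV_{i,1}V_{g-i,1}=O(V_g)$.

**(I3)** [MP19]. For each $s>0$, $\mathbb P_g(\operatorname{sys}X>s)\to\exp(-\int_0^s\frac{\cosh t-1}tdt)$.

**(I4)** [Wo85]. In any Fenchel–Nielsen coordinates, the Weil–Petersson volume is $\prod d\ell_i\,d\tau_i$.

**(I5)** [Ra87], with uniform constants in [Mat13]. There are $C,\kappa>0$, depending only on a positive lower bound for $\lambda_1(X)$, such that for smooth $f_1,f_2$ on $M$ and $h\in G$,
$$\Big|\int f_1(u)f_2(uh)\,d\mathrm{vol}-\int f_1\,d\mathrm{vol}\int f_2\,d\mathrm{vol}\Big|\le C\|h\|^{-\kappa}\|f_1\|_{C^3}\|f_2\|_{C^3}.$$
(The Cartan decomposition reduces this to the case of the geodesic flow.)

We also need three elementary facts. A hyperbolic element $h$ of translation length $\ell$ moves a point $z$ at distance $\varrho$ from its axis according to
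$$\sinh\tfrac12d(z,hz)=\cosh\varrho\,\sinh\tfrac\ell2. \tag{1}$$
The shortest loop at a point is simple, so (1) gives
$$\operatorname{area}\{\operatorname{inj}\le s\}\le4\sinh s\cdot\#\{\text{simple closed geodesics of length}\le2s\}. \tag{2}$$
Finally, a line at distance $s$ from a point has visual half-angle $\beta$, where $\cot\beta=\sinh s$. The ray at angle $\psi<\beta$ from the perpendicular meets it at a time $t$ with $\tanh t=\cos\beta/\cos\psi$. Hence
$$t\le\log\frac1{\beta-\psi}+O(1). \tag{3}$$

**Parameters.** Set
$$\eta=\Lambda^{-5},\quad n=\lfloor\Lambda^{20}\rfloor,\quad\alpha=(1-\eta)\frac\pi n,\quad\sinh r=\cot\alpha,\quad\varepsilon=\alpha^3,\quad L=\alpha^{-12},$$
$$\rho=\Lambda+2\log\Lambda-2r+5,\qquad D_j=10^{-4j}\sqrt\Lambda,\qquad w_j=D_j/1000 .$$
Thus $r=20\log\Lambda+O(1)$ and $e^\rho/g=O(\Lambda^2\alpha^2)$.

For independent uniform points $z,z'\in X$, let $N_\rho$ count the geodesic arcs of length at most $\rho$ from $z$ to $z'$. Define
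$$\operatorname{def}(X)=\mathbb E(N_\rho-1)_+=\frac{A(\rho)}{|X|}-\mathbb P\big(d(z,z')\le\rho\big).$$

For $j=0,1,2$, let $\mathcal G_j$ be the set of surfaces with the following properties.

- **(G1)** $1/\log\Lambda\le\operatorname{sys}X\le\log\Lambda$, and at most $\Lambda^3$ simple closed geodesics have length at most $2\log\Lambda$.
- **(G2)** For every $z\in\mathbb H$, the elements moving $z$ by at most $D_j$ generate a cyclic group $Z_j(z)$.
- **(G3)** $h(X)\ge4^{-j}/20$.
- **(G4)** $\operatorname{def}(X)\le(j+1)\alpha^3$.

Then $\mathcal G_0\subset\mathcal G_1\subset\mathcal G_2$. By Cheeger's inequality, (I5) holds uniformly on $\mathcal G_2$.

**Lemma 4.** $\mathbb P_g(\mathcal G_0)\to1$.

*Proof.* Conditions (G1)–(G3) follow from (I1)–(I3) and Markov's inequality.

For (G4), note that $\operatorname{def}(X)$ is at most $A(\rho)/|X|$ times the volume of the set of unit vectors whose geodesic stops minimizing before time $\rho$. At the cut point of such a geodesic from $z$, two minimizing segments form an essential simple closed curve. So the lifted ray meets the bisector of $\tilde z$ and $h\tilde z$, where $h$ represents a simple closed geodesic and $d(\tilde z,h\tilde z)\le2\rho$. The proportion of directions meeting this bisector is at most $1/\sinh\frac12d(\tilde z,h\tilde z)$.

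Integrate over $z$ and unfold to the cylinders $\langle h\rangle\backslash\mathbb H$. By (1), on (G1) the volume in question is at most
$$\frac{C\Lambda}g\sum_{\gamma\text{ simple},\ \ell(\gamma)\le2\rho}\frac{\ell(\gamma)}{\sinh(\ell(\gamma)/2)} .$$
By (I2), $\mathbb E_g[\operatorname{def}(X);\text{(G1)}]\le C\Lambda^3(e^\rho/g)^2=O(\Lambda^7\alpha^4)=o(\alpha^3)$. Apply Markov's inequality. ∎

## 3. Twisting preserves good surfaces

Let $\gamma$ be a family of disjoint oriented simple closed geodesics, each longer than $w$, of total length at most $\sqrt g$. Call it *$w$-collared* if the closed half-collars of width $w$ on the **right** sides of the curves are embedded and pairwise disjoint. We call these half-collars simply collars.

Let $X_t$ be obtained by twisting each $\gamma_i$ by $t_i\in\mathbb R/\ell(\gamma_i)\mathbb Z$. We identify $X\setminus\gamma$ with $X_t\setminus\gamma$. The family is still $w$-collared in $X_t$.

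A complete geodesic crossing $\gamma$ traverses an entire collar at each crossing. This has two consequences.

- **(C1)** Closed geodesics shorter than $w$ avoid $\gamma$. So they are the same in $X$ and $X_t$.
- **(C2)** A geodesic arc of length $T$ with endpoints outside the collars meets $\gamma$ at most $T/w$ times. So such arcs with $T<w$ are the same in $X$ and $X_t$.

**Lemma 5.** *If $j\in\{0,1\}$, $X\in\mathcal G_j$ and $\gamma$ is $w_j$-collared, then $X_t\in\mathcal G_{j+1}$ for all $t$.*

*Proof.* Write $w=w_j=10D_{j+1}$. Condition (G1) follows from (C1).

For (G2), consider the loops of length at most $D_{j+1}$ at $z\in X_t$. If $d(z,\gamma)>D_{j+1}$, they avoid $\gamma$. Otherwise move the base point by at most $2D_{j+1}$, to a point just left of $\gamma$ and outside the collars. The corresponding geodesic loops have length at most $5D_{j+1}<w$, so they avoid $\gamma$ by (C2). In both cases we obtain loops of length less than $D_j$ in a component of the cut surface. This component is $\pi_1$-injective in $X$, so the loops generate a cyclic group.

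For (G3), let $S\subset X_t$ be a smooth domain with boundary transverse to $\gamma$. The normal segment across the collar from a point of $S\cap\gamma$ either meets $\partial S$ or lies in $S$. Projection of the collar onto $\gamma$ is $1$-Lipschitz, so
$$\ell(S\cap\gamma)\le\ell(\partial S)+\operatorname{area}(S)/\sinh w .$$
Viewed in $X$, the set $S$ has perimeter at most $\ell(\partial S)+2\ell(S\cap\gamma)$. Hence $h(X)\le3h(X_t)+2/\sinh w$.

For (G4), the expected number of arcs of length at most $\rho$ that join two uniform points of $X$ and meet $\gamma$ is $O(\rho\,\ell(\gamma)/g)$. This follows from invariance of $\mathrm{vol}$ under the geodesic flow. All other arcs persist in $X_t$. So $\operatorname{def}(X_t)\le\operatorname{def}(X)+O(\Lambda/\sqrt g)$. ∎

## 4. Random closed geodesics

Put
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n^-_\xi=\begin{pmatrix}1&0\\\xi&1\end{pmatrix},\qquad n^+_\zeta=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix}.$$
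The geodesic flow is $u\mapsto ua_t$. Let $B(I,T,J)=\{n^-_\xi a_\tau n^+_\zeta:\xi\in I,\ \tau\in T,\ \zeta\in J\}$. Haar measure is proportional to $e^\tau d\xi\,d\tau\,d\zeta$. We write $|B|$ for the Haar measure that induces $\mathrm{vol}$ on $M$.

The next lemma uses the method of Margulis and Eskin–McMullen [EM93]. Dozier and Sapir [DS23] applied Margulis's method in large genus.

**Lemma 6.** *Let $X\in\mathcal G_2$. Let $I,J\subset[-1,1]$ be intervals, and let $T=[t,t+\delta)$ with $g^{-2}\le\delta\le1$. Suppose $e^t|I||J|\ge e^{\Lambda^2}$. Then for all $u,v\in M$,*
$$\#\{h\in B(I,T,J):uh=v\}=(1+O(1/g))\,|B(I,T,J)| .$$

*Proof.* Left and right translations rescale $I$ and $J$ and shift $T$. So we may assume $I=J=[0,1)$ and $t\ge\Lambda^2$. Call this box $B$.

All entries of $h\in B$ are $O(h_{11})$, and $(\xi,e^{\tau/2},\zeta)=(h_{21}/h_{11},\,h_{11},\,h_{12}/h_{11})$. So multiplying on either side by an element within $g^{-10}$ of the identity changes these coordinates $\xi,\tau,\zeta$ by $O(g^{-10})$. Let $B^\pm$ be $B$ enlarged or shrunk by this amount. Then $|B^\pm|=(1+O(g^{-8}))|B|$.

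Let $\phi\ge0$ be a smooth bump of integral $1$ supported within $g^{-10}$ of the identity. Its copies $\phi_u,\phi_v$ on $M$, centred at $u$ and $v$, have $C^3$ norm $g^{O(1)}$. The count lies between the two numbers
$$\int_{B^\pm}\int_M\phi_u(z)\phi_v(zh)\,d\mathrm{vol}(z)\,dh .$$
By (I5), these equal $|B^\pm|(1+O(g^{O(1)}e^{-\kappa\Lambda^2/2}))$. ∎

The next lemma is the main use of the scarcity of short loops. In Lemmas 7 and 8, $X\in\mathcal G_j$ and $W=c\sqrt\Lambda\le D_j/30$, with $c>0$ fixed.

**Lemma 7.** *Fix $z\in X$, $u\in M$ and a constant $C$. Let $\xi$ be uniform in an interval $I\subset[-1,1]$, and suppose $e^t|I|\ge e^{5W/2}$. Let $p$ be the base point of $un^-_\xi a_t$. Then the event*
$$d(p,z)\le W+C\quad\text{or}\quad\operatorname{inj}(p)\le W+C$$
*has negligible probability. The same holds for $un^+_\xi a_{-t}$, and for the point at time $t$ on the ray obtained by rotating $u$ through the angle $\xi$.*

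*Proof.* Put $V=W+C$. The point $p$ is uniform on a horocycle segment of length $e^t|I|$. Split its lift into pieces with lengths in $[e^{2V},2e^{2V}]$. Each piece lies within $5V$ of its midpoint.

The lifts of $z$ within $V$ of one piece are within $12V\le D_j$ of each other. By (G1) and (G2), there are at most $\Lambda$ of them.

An element moving some point of the piece by at most $2V$ moves its midpoint by at most $12V$. So all such nontrivial elements share an axis. By (1), the points of the piece with $\operatorname{inj}\le V$ satisfy $\cosh\varrho\le\Lambda e^V$, where $\varrho$ is the distance to this axis.

For $S\ge1$, a horocycle meets the neighbourhood $\{\sinh\varrho\le S\}$ of a line in length $O(S)$. Indeed, at the point $s+i$ we have $\sinh\varrho=|s^2+1-b^2|/2b$ for the line $|z|=b$, and $\sinh\varrho=|s|$ for the imaginary axis. A ball of radius $V$ lies in such a neighbourhood with $S=e^V$. So the bad proportion of each piece is $O(\Lambda e^{-V})$, which is negligible.

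The second case is symmetric. In the third, the point lies within $O(1)$ of the base point of $un^-_{\pm\tan(\xi/2)}a_t$, so the first case applies. ∎

A *candidate at $u\in M$* is an element
$$h=n^-_\xi a_\tau n^+_\zeta\in B_0:=B([0,\varepsilon),[L,L+1),[0,\varepsilon))\qquad\text{with }uh=u .$$
Put $Q=|B_0|$, which depends only on $g$. By Lemma 6, on $\mathcal G_2$ every $u$ has $(1+O(1/g))Q$ candidates.

The eigenvectors of $h$ are $(1,\xi+O(e^{-L}))$ and $(-\zeta+O(e^{-L}),1)$. So $h=c_ha_\ell c_h^{-1}$, with $c_h=1+O(\varepsilon)$ and $\ell=L+O(1)$. The orbit $uc_ha_t$ is closed, with period $\ell$. Let $\sigma(t)$ be its base point. The eigenvector estimates also give
$$\begin{aligned}d(uc_ha_t,\,un^-_\xi a_t)&=O(\varepsilon)&&\text{for }0\le t\le L-\sqrt L,\\ d(uc_ha_t,\,un^+_{-\zeta}a_t)&=O(\varepsilon)&&\text{for }0\le-t\le L-\sqrt L.\end{aligned} \tag{4}$$

**Lemma 8.** *Choose a candidate at $u$ uniformly.*

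*(a) If $z\in X$ and $3W\le|t|\le0.7L$, the probability that $d(\sigma(t),z)\le W$ or $\operatorname{inj}\sigma(t)\le W$ is negligible.*

*(b) If $|s-t|\ge6W$ and $0,s,t$ lie in an interval of length $0.7L$, the probability that $d(\sigma(s),\sigma(t))\le W$ is negligible.*

*(c) If $f:M\to[0,1]$ is $g$-Lipschitz and $L'=L-2\sqrt L$, then*
$$\mathbb E\,\Big|\frac1{L'}\int_0^{L'}f(un^-_\xi a_t)\,dt-\int f\,d\mathrm{vol}\Big|=O(\alpha^5).$$

*Proof.* Let $T_\pm\ge0$ with $T_++T_-\le L-\sqrt L$. Divide $[0,\varepsilon)^2$ into $\lceil e^{T_+}\rceil\times\lceil e^{T_-}\rceil$ equal rectangles and apply Lemma 6 to each. This couples $(\xi,\zeta)$ with a uniform $(\xi',\zeta')\in[0,\varepsilon)^2$ so that, with probability $1-O(1/g)$,
$$|\xi-\xi'|\le e^{-T_+},\qquad|\zeta-\zeta'|\le e^{-T_-}.$$
By (4), $\sigma(t)$ is then within $O(1)$ of the base point of $un^-_{\xi'}a_t$ on $[0,T_+]$, and of $un^+_{-\zeta'}a_t$ on $[-T_-,0]$. Now (a) follows from Lemma 7.

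For (b), suppose $s<t$. Either $t\ge\max(s,0)+3W$ or $s\le\min(t,0)-3W$, and the two cases are symmetric. In the first, condition on $\zeta'$ and on the subinterval of length about $\varepsilon e^{-\max(s,0)}$ containing $\xi'$. This fixes $\sigma(s)$ up to $O(1)$, and Lemma 7 applies at time $t$.

For (c), the coupling with $T_+=L-\sqrt L$ lets us replace $\xi$ by $\xi'$ at cost $O(1/g)$. Integrate Lemma 6 against $f(v)$, with $T=[t,t+g^{-2})$ and $J=[0,g^{-2})$. It shows that $f(un^-_{\xi'}a_t)$ has mean $\int f+O(1/g)$ over any interval $I$ with $e^t|I|\ge e^{2\Lambda^2}$.

On intervals of length about $g^{-2}e^{-s}$, the function $f(un^-_{\xi'}a_s)$ is constant up to $O(1/g)$. So the product of the values of $f-\int f$ at times $s$ and $t\ge s+3\Lambda^2$ has mean $O(1/g)$. The mean square of the expression in (c) is therefore $O(\Lambda^2/L)=O(\alpha^{10})$. ∎

## 5. Surrounding marked points

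### Marks

A vector $v\in M$ based at $x$ divides the directions at $x$ into $n$ equal closed *sectors*, one of them centred at $v$. A *mark* is such a vector together with a nonempty set $P_x$ of sectors, called its *pattern*. We refer to a mark by its base point. A *configuration* $\omega$ is a surface with at most four labelled marks.

Suppose $X\in\mathcal G_j$. If $Z_j(\tilde x)$ is nontrivial, its open Dirichlet domain at $\tilde x$ is a strip bounded by two lines at distance $\operatorname{inj}(x)$ from $\tilde x$. Let $\Omega_x$ be the set of directions whose rays stay in the strip. It consists of two arcs, and its proportion of the circle is $\theta(\operatorname{inj}x)$, where
$$\theta(s)=\tfrac2\pi\arctan\sinh s .$$
If $Z_j(\tilde x)$ is trivial, let $\Omega_x$ be the whole circle. Put $\theta_*=\theta(\frac12\operatorname{sys}X)$. On (G1) we have $\theta_*\ge c/\log\Lambda$.

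The *maximal pattern* consists of all sectors contained in $\Omega_x$. Its size is $n$ times the proportion of $\Omega_x$, up to an error of at most $4$. There are $O(n^4)$ possible maximal patterns.

A configuration is **$j$-good** if $X\in\mathcal G_j$, the marks are more than $D_j$ apart, and each $P_x$ is contained in $\Omega_x$.

### Systems of curves

Index the sectors of all the patterns by $i=1,\dots,K$, where $K\le4n$. Let $p_i$ be the central vector of sector $i$. Let $b\in G$ be the motion "go forward by $r$, then turn left by $\pi/2$", and put $u_i=p_ib$.

A *system* is a choice of a candidate $h_i$ at each $u_i$. Write $\gamma_i$ for the resulting closed geodesic, $\sigma_i$ for its parametrization, $\ell_i$ for its period, and $c_i=c_{h_i}$.

A lift $\tilde x$ of a mark determines a lift $A_i$ of $\gamma_i$ for each $i\in P_x$. The line $A_i$ has $\tilde x$ on its left. Since $bc_ib^{-1}=1+O(\alpha^2)$, its endpoints are seen from $\tilde x$ at angles $\pm\alpha+O(\alpha^2)$ from $p_i$. So its closed right half-plane lies inside the open cone over sector $i$. The perpendicular from $\tilde x$ to $A_i$ is the *leg* of $i$.

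In a $j$-good configuration, the *cluster* of $\tilde x$ is the family of lines $zA_i$ with $z\in Z_j(\tilde x)$ and $i\in P_x$. Translates of the Dirichlet strip are disjoint. Therefore:

> **(∗)** The closed right half-planes of the lines in a cluster are pairwise disjoint, and none contains $\tilde x$.

Fix $j\in\{0,1\}$ and put $w=w_j$. A system on any configuration is *admissible* if:

- $\gamma=(\gamma_i)$ is a $w$-collared family of distinct simple closed geodesics, each traversed once;
- the marks lie outside the collars;
- each leg meets $\gamma$ only at its endpoint.

A *random system* consists of independent uniform candidates.

**Lemma 9.** *On a $j$-good configuration, a random system is admissible with probability $1-o(1)$, uniformly.*

*Proof.* Index the lifts of $\gamma_i$ by cosets of the cyclic group generated by the candidate. Suppose two differently indexed lifts, of $\gamma_i$ and $\gamma_k$, come within $2w$ of each other at parameters $s\bmod\ell_i$ and $t\bmod\ell_k$.

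We claim that, outside a negligible event, both parameters are always within $40w$ of $0$. Suppose $t$ is not. Round parameters to integers and take a union bound over the polylogarithmically many choices. There are three cases.

- If $i\ne k$, condition on $h_i$ and use Lemma 8(a) with $W=3w$.
- If $i=k$ and $s,t$ are within $20w$ modulo $\ell_i$, then $\operatorname{inj}\sigma_i(t)\le11w$. Use Lemma 8(a) with $W=12w$.
- Otherwise, choose representatives with $0,s,t$ in an interval of length $2\ell_i/3$. Use Lemma 8(b) with $W=3w$.

This proves the claim.

When $|s|,|t|\le40w$, the two associated lifts of marks are within $100w<D_j$ of each other. So they are lifts of the same mark and differ by an element of $Z_j$. The two lines thus belong to one cluster. By (∗), right half-collars of differently indexed lifts are disjoint. This gives the first condition of admissibility.

Any other lift that meets the leg of $i$, or comes within $w$ of $\tilde x$, passes within $2w$ of the point of $A_i$ with parameter $0$. So it belongs to the cluster of $\tilde x$. Now (∗) gives the other two conditions. ∎

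### The invariant measure

Let $\nu$ be a measure on configurations of the following form. The surface has law $\mathbb P_g$ restricted to (G1). Given the surface, the marks are independent, and each has one of two prescribed types.

- *Uniform:* $v$ has law $\mathrm{vol}$, and the pattern is fixed in advance.
- *Systolic:* $v$ is uniform among the unit vectors tangent to shortest closed geodesics. The pattern consists of the sectors lying within angle $\pi\theta_*/2$ of a normal to $v$. On $\mathcal G_j$, this is the maximal pattern.

Define a measure on pairs (configuration, admissible system) by
$$\hat\nu(F)=\int Q^{-K}\sum_{\text{admissible systems}}F\;d\nu .$$
By Lemma 6, the total weight above a configuration with $X\in\mathcal G_2$ is at most $1+o(1)$. On such configurations, the weights agree with the law of a random system up to a factor $1+o(1)$.

**Lemma 10.** *The measure $\hat\nu$ is invariant under twisting the $\gamma_i$ by fixed fractions of their lengths.*

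*Proof.* An admissible system is determined by its ordered oriented multicurve and its legs. Indeed, $h_i\in G$ is determined by $\ell_i$ and by the initial angle and length of the leg. So admissibility, including the requirement $h_i\in B_0$, depends only on the cut surface with its marks and legs.

Sum first over multicurves, then integrate over marks, then sum over legs. For each topological type of multicurve, the first sum unfolds to an integral over the cover of $\mathcal M_g$ parametrizing pairs $(X,\gamma)$. Twisting preserves its volume by (I4). The identification $X\setminus\gamma=X_t\setminus\gamma$ preserves Liouville measure. By (C1), it also preserves (G1) and the law of a systolic mark. ∎

Write $\mathbb P_t$ for probability over independent uniform twists, and $\bar F$ for the average of $F$ over them. Lemma 10 gives, for $F,F'\ge0$,
$$\hat\nu(F\,\overline{F'})=\hat\nu(\bar F\,F'). \tag{5}$$

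## 6. The probability that marks are far apart

Let $R\in[\Lambda,\Lambda+2\log\Lambda]$ be a measurable function of $\operatorname{sys}X$, and put $\mu=e^R/4g\le\Lambda^2$. Fix a simple graph on the marks. Let $H$ be the event that $d(x,y)>R$ for every edge $xy$, and put
$$m=\mu\sum_{\text{edges }xy}\frac{|P_x||P_y|}{n^2}.$$
Both $R$ and $m$ are unchanged by twisting along an admissible system.

Let $xy$ be an edge, $i\in P_x$ and $k\in P_y$. A geodesic arc from $x$ to $y$ is *direct of type $(i,k)$* if:

- its length is in $[R/2,R]$ and it meets $\gamma$ exactly twice;
- its first and last pieces are homotopic in the cut surface to the legs of $i$ and $k$, with endpoints sliding on the boundary.

Let $E_{ik}$ be the event that $X_t$ contains such an arc. It depends only on $(t_i,t_k)$. Let $A_0$ be the event that no $E_{ik}$ occurs. Let $\Delta$ be the sum of $\mathbb P_t(E\cap E')$ over pairs of distinct events of this family that share an index.

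Call an admissible system *balanced* if
$$\Big|\sum\mathbb P_t(E_{ik})-m\Big|\le\frac1\Lambda,\qquad\max\mathbb P_t(E_{ik})\le\Lambda^3\alpha^2,\qquad\Delta\le\frac1\Lambda .$$

**Lemma 11.** *On a $j$-good configuration, a random system is admissible and balanced with probability $1-o(1)$, uniformly.*

*Proof.* **Step 1: direct arcs seen in $X$.** As seen from the right side of $\gamma_i$, twisting by $t$ moves $p_i$ to
$$p_i(t)=u_ic_ia_tc_i^{-1}b^{-1}\in M$$
(with a suitable sign convention for $t$). A lift of $\gamma_i$ is attached to each lift of $p_i(t)$, in the same relative position as $A_i$ is to $p_i$.

No lift of $\gamma$ separates $\tilde x$ from $A_i$, since none crosses the leg. So all of $A_i$ is visible from $\tilde x$. Consequently, direct arcs of type $(i,k)$ in $X_t$ correspond exactly to arcs in $X$ with the following properties. They join the base points of $p_i(t_i)$ and $p_k(t_k)$ and have length in $[R/2,R]$. They cross the two attached lines in order, and they avoid $\gamma$ between these crossings.

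**Step 2: equidistribution.** Let $\lambda_i$ be the law of $p_i(t)$ for uniform $t$. Let $\lambda$ be a product of $d\le3$ of these measures with distinct indices. For $S\subset M^d$, let $S^+$ be its $\alpha^{3/2}$-neighbourhood. We claim that
$$\mathbb E\big(\lambda(S)-\mathrm{vol}(S^+)\big)_++\mathbb E\big(\mathrm{vol}(S)-\lambda(S^+)\big)_+=O(\alpha^5). \tag{6}$$

By (4), $p_i(t)$ is within $O(\alpha^2)$ of $u_in^-_{\xi_i}a_tb^{-1}$ for $t\in[0,L']$. This range omits a fraction $O(\alpha^6)$ of the period. Take a function with values in $[0,1]$ and polylogarithmic Lipschitz constant, equal to $1$ within $\alpha^{3/2}/3$ of $S$ and to $0$ beyond $2\alpha^{3/2}/3$. Apply Lemma 8(c) to it in one variable at a time, using independence of the candidates. This proves (6).

**Step 3: connections.** For an integer $|s|\le2$, an *$s$-connection* between $p,q\in M$ is a geodesic arc between their base points such that:

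- its length lies in $[R/2-s,\,R+s\eta]$;
- its directions pointing away from the two endpoints are within angle $(1+s\eta)\alpha$ of $p$ and $q$ respectively.

Let $C_s\subset M^2$ be the set of pairs having an $s$-connection. Since $\alpha^{3/2}=o(\eta\alpha)$, we have $C_s^+\subset C_{s+1}$ for $s\le1$.

Put $\pi_0=\mu/n^2$. For every fixed $p$ and uniform $q$, unfolding shows that the expected number of $s$-connections is
$$\frac{A(R+s\eta)-A(R/2-s)}{|X|}\Big(\frac{(1+s\eta)\alpha}\pi\Big)^2=(1+O(\eta))\,\pi_0. \tag{7}$$

Since $\alpha\sinh r\le1$, a connection passes within $2$ of the base point of $pa_r$ at time $r$, and similarly at its other end. So distinct connections give distinct arcs of length at most $R-2r+5\le\rho$ between the base points of $pa_r$ and $qa_r$. For uniform $(p,q)$, these base points are independent and uniform. Thus (G4) gives
$$\mathrm{vol}(C_s)=(1+O(\eta))\,\pi_0+O(\alpha^3). \tag{8}$$

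**Step 4: obstructions.** By Step 1, $E_{ik}$ implies $(p_i(t_i),p_k(t_k))\in C_1$.

Conversely, by (3), a $(-1)$-connection crosses the attached lines within time $2r$ of its ends. It gives a direct arc unless its middle part meets $\gamma$. Because of the collars, such a meeting occurs at time at least $w$ from both ends. The curve met differs from $\gamma_k$ or from $\gamma_i$. By symmetry, consider the first case.

Condition on $t_i$ and on all candidates except $h_k$. Let $S$ be the set of $q$ whose base point is reached from that of $p_i(t_i)$ by an arc of length at most $R$ meeting $\bigcup_{l\ne k}\gamma_l$ at a time at least $w$.

By unfolding, $\mathrm{vol}(S^+)$ is at most $O(\Lambda^2)$ times the proportion of rays that come within $1$ of these curves at a time in $[w-1,R+1]$. This is negligible, by Lemma 7 with $W=w/3$ and a union bound over integer times and a $1$-net of the curves. By (6), $\mathbb E\lambda_k(S)=O(\alpha^5)$.

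**Step 5: conclusion.** Combine Step 4 with (6)–(8). Taking expectations on the event of admissibility, we get
$$\mathbb E|\mathbb P_t(E_{ik})-\pi_0|=O(\eta\pi_0+\alpha^3),\qquad\mathbb E(\mathbb P_t(E_{ik})-2\pi_0)_+=O(\alpha^5).$$
Since (7) holds for every $p$, (6) with $d=3$ also gives
$$\mathbb E\,\mathbb P_t(E_{ik}\cap E_{il})=O(\pi_0^2+\alpha^5)\qquad(k\ne l).$$

There are $O(\alpha^{-2})$ events and $O(\alpha^{-3})$ pairs sharing an index. Also $\pi_0\le\Lambda^2\alpha^2$. By Markov's inequality, the three balance conditions fail with probabilities $O(\Lambda^{-2})$, $O(\alpha)$ and $O(\Lambda^5\alpha)$ respectively. Lemma 9 completes the proof. ∎

The next lemma combines the Lovász local lemma [EL75] with an inequality of Suen type [Ja98].

**Lemma 12.** *For a balanced system, $\mathbb P_t(A_0)=(1+o(1))e^{-m}$. Moreover, $\mathbb P_t(F\mid A_0)\le2\mathbb P_t(F)$ for every event $F$ determined by at most $\Lambda$ of the twists.*

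*Proof.* For such an $F$, call $E_{ik}$ *near* if it uses one of these twists, and *far* otherwise. The near events have total probability at most $\delta:=\Lambda K\Lambda^3\alpha^2=O(\Lambda^{-16})$.

For a subfamily $\mathcal F$ of the $E_{ik}$, let $A_{\mathcal F}$ be the event that none of its members occurs. We prove by induction on $|\mathcal F|$ that $\mathbb P_t(A_{\mathcal F})>0$ and
$$\mathbb P_t(F\mid A_{\mathcal F})\le\mathbb P_t(F)/(1-2\delta). \tag{9}$$
Positivity follows from (9) for a smaller family. If $\mathcal F$ has no near member, (9) follows from independence. Otherwise,
$$\mathbb P_t(F\mid A_{\mathcal F})\le\frac{\mathbb P_t(F)}{1-\sum_{E\text{ near}}\mathbb P_t(E\mid A_{\rm far})},$$
and the sum is at most $2\delta$ by induction.

Now take $F=E$ to be one of the $E_{ik}$, not in $\mathcal F$. Applying (9) to the events $E\cap E'$ gives
$$\mathbb P_t(E\mid A_{\mathcal F})\ge\mathbb P_t(E\cap A_{\rm near}\mid A_{\rm far})\ge\mathbb P_t(E)-2\sum_{E'\text{ near}}\mathbb P_t(E\cap E').$$
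Order the events and multiply the conditional probabilities. This gives $-\log\mathbb P_t(A_0)=m+O(1/\Lambda+\delta m+\Delta)=m+o(1)$. ∎

Say that a set $\Phi'$ of configurations *absorbs* $\Phi$ if it contains every twist of every $\omega\in\Phi$ along every admissible system.

**Proposition 13 (upper bound).** *Let $\Phi$ be a measurable set of $j$-good configurations, absorbed by a measurable set $\Phi'\subset\{X\in\mathcal G_2\}$. Then, uniformly,*
$$\nu(\Phi\cap H)\le(1+o(1))\,e^{-\inf_\Phi m}\,\nu(\Phi').$$

*Proof.* Let $F$ be the indicator that $\omega\in\Phi$ and the system is balanced. Let $F'$ be the indicator of $\bar F>0$. It is twist invariant, and $F\le F'$ almost everywhere by (5).

Where $F'=1$, we have $\omega\in\Phi'$, and Lemma 12 gives $\overline{\mathbf 1_H}\le\mathbb P_t(A_0)\le(1+o(1))e^{-\inf_\Phi m}$. By Lemma 11 and (5),
$$(1-o(1))\,\nu(\Phi\cap H)\le\hat\nu(F\mathbf 1_H)\le\hat\nu(F'\mathbf 1_H)=\hat\nu(F'\,\overline{\mathbf 1_H}).$$
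Finally, $\hat\nu(F')\le(1+o(1))\nu(\Phi')$. ∎

**Proposition 14 (lower bound).** *Take two marks joined by an edge. Let $x$ be uniform with the full pattern, and let $y$ be either of the same type or systolic. Suppose $m$ is constant. If $\Phi_j$ denotes the set of $j$-good configurations, then*
$$\nu(\Phi_1\cap H)\ge(1-o(1))\,e^{-m}.$$

*Proof.* We use admissibility with $w=w_0$. By Lemma 4, (2) and (I2), we have $\nu(\Phi_0)=1-o(1)$. By Lemma 5, (C1) and (C2), $\Phi_1$ absorbs $\Phi_0$.

Call a geodesic arc from $y$ to $x$ of length at most $R$ *exceptional* if it is not direct, and either it is shorter than $R/2$ or it starts within angle $4\pi/n$ of a sector of $P_y$. Let $N$ count the exceptional arcs.

A minimizing arc of length at most $R$ is direct or exceptional. This is clear for the full pattern. For a systolic mark, (3) shows that a ray in any excluded direction leaves the Dirichlet strip within time $O(\log\Lambda)$, and then stops minimizing.

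We first show that
$$\hat\nu(\mathbf 1_{\Phi_1}N)=O(\Lambda^{-3}). \tag{10}$$
Fix $X\in\mathcal G_1$ and the mark $y$. Unfold the sum over arcs and the integral over the mark $x$. This gives a measure of total mass $A(R)/|X|\le\Lambda^2$. After normalization, the arc $c$ has uniform initial direction, its length $T$ has density proportional to $\sinh T$, and the vector at $x$ has uniform angle. These three variables are independent. Then choose a random system.

Put $W=D_1/100$, and lift $c$ to an arc from $\tilde y$ to $\tilde x$. We discard four events.

1. $T<R/2$. This has negligible probability.
2. The arc starts within $4\pi/n$ of $P_y$, but at one of its ends it is not within angle $(1-\eta)\alpha$ of the centre of a sector of the pattern. This has probability $O(\eta)$.
3. $d(c(s),y)\le W$ for some $s\ge3W$, or $d(c(s),x)\le W$ for some $s\le T-3W$. This is negligible by Lemma 7 and a union bound over integer $s$. For the second part, first condition on the initial direction to precision $e^{-s}$, which fixes $c(s)$ up to $O(1)$.
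4. The arc meets some $\sigma_i(t)$ with $W/2\le|t|\le\ell_i/2$. Given the arc and the marks, this is negligible by Lemma 8(a), applied with $W/10$.

Suppose none of these events occurs, $\omega\in\Phi_1$, and the system is admissible. By the exclusion of 3, the only lift of $x$ within $W$ of the arc is $\tilde x$, and the only lifts of $y$ within $W$ lie in $Z_1(\tilde y)\tilde y$. By the exclusion of 4, every lift of $\gamma$ that the arc meets therefore belongs to the cluster of $\tilde x$ or of $\tilde y$, formed with $Z_1$.

A ray that enters a half-plane never leaves it. So by (∗) the arc meets at most one line in each cluster. If it starts within $4\pi/n$ of $P_y$, then by (3) and the exclusion of 1 and 2 it is direct. In no case is it exceptional. The left side of (10) is thus $O(\Lambda^2\eta)$, which proves (10).

Let $F$ be the indicator that $\omega\in\Phi_0$, the system is balanced, and $\bar N\le1/\Lambda$. By (5) and (10),
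$$\hat\nu(\mathbf 1_{\Phi_0}\bar N)=\hat\nu(\overline{\mathbf 1_{\Phi_0}}\,N)\le\hat\nu(\mathbf 1_{\Phi_1}N)=O(\Lambda^{-3}).$$
With Lemma 11 and Markov's inequality, this gives $\hat\nu(F)\ge1-o(1)$.

Suppose $F=1$. For a set $S$ of indices, let $F_S$ be the event that some exceptional arc meets exactly the curves indexed by $S$. It depends only on the twists in $S$. By (C2), it is empty unless $|S|\le R/w\le\Lambda$. Also $\sum_S\mathbb P_t(F_S)\le\bar N$. Lemma 12 gives
$$\overline{\mathbf 1_H}\ge\mathbb P_t(A_0)\Big(1-\sum_S\mathbb P_t(F_S\mid A_0)\Big)\ge(1-o(1))e^{-m}.$$
Since $\bar F\le\mathbf 1_{\Phi_1}$, we conclude that
$$(1+o(1))\,\nu(\Phi_1\cap H)\ge\hat\nu(\bar F\,\mathbf 1_H)=\hat\nu(F\,\overline{\mathbf 1_H})\ge(1-o(1))e^{-m}.\qquad∎$$

## 7. Proof of Theorem 1

The radius in Theorem 1 is the one for which
$$\mu=\frac{e^R}{4g}=\Lambda\max(2,1/\theta_*).$$
Fix $0<\delta<1$. On (G1), all radii used below lie in $[\Lambda,\Lambda+2\log\Lambda]$.

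### Upper bound

Define $R$ by $\mu=(1+\delta)\Lambda\max(2,1/\theta_*)$. Let $x,y$ be the base points of independent uniform unit vectors.

If $X\in\mathcal G_0$ and $\operatorname{diam}X>R+2/\Lambda$, then two embedded balls of radius $1/\Lambda$ are more than $R$ apart. Hence
$$\mathbb P_g(\mathcal G_0,\ \operatorname{diam}X>R+2/\Lambda)\le C\Lambda^4g^2\;\mathbb P(X\in\mathcal G_0,\ d(x,y)>R). \tag{11}$$

Call a point *thin* if its injectivity radius is at most $\log\Lambda$. By (G1) and (2), the thin points have total area at most $2\Lambda^4$. Split the event on the right of (11) according to the two maximal patterns, and according to which of $x,y$ are thin. There are $O(n^8)$ cases.

Consider a case with $k\in\{0,1,2\}$ thin marks. Apply Proposition 13 with $j=0$, using uniform marks with these two patterns. Let $\Phi$ be the set of $0$-good configurations in this case. Let $\Phi'$ require $X\in\mathcal G_1$ and that the same $k$ marks be thin. It absorbs $\Phi$ by Lemma 5 and (C2), and $\nu(\Phi')\le(\Lambda^4/g)^k$.

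On $\Phi$ we have $m\ge(1-o(1))\theta_*^k\mu$. Thus
$$m\ge\begin{cases}(2+\delta)\Lambda,&k=0,\\(1+\delta/2)\Lambda,&k=1,\\c\Lambda/\log\Lambda,&k=2.\end{cases}$$
In each case $g^2e^{-\inf m}\nu(\Phi')$ is negligible. So the right side of (11) tends to $0$. By Lemma 4, $\operatorname{diam}X\le R+2/\Lambda$ with probability tending to $1$.

### Lower bound from two typical points

Define $R$ by $\mu=(2-\delta)\Lambda$. Sample $q=\lfloor g^{1-\delta/4}\rfloor$ independent uniform points of $X$. Call a sample point *isolated* if its injectivity radius exceeds $D_1/2$ and it is more than $D_1$ from every other sample point.

Let $Y$ count the unordered pairs of isolated points at distance more than $R$, with $Y=0$ off $\mathcal G_1$. Put $z=\binom q2e^{-\mu}$, which tends to infinity.

Given $X$ and two sample points, the probability that another sample point lies within $D_1$ of either is $O(qe^{D_1}/g)=o(1)$. So Proposition 14 gives $\mathbb EY\ge(1-o(1))z$.

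Distinct isolated points with full patterns form a $1$-good configuration. Apply Proposition 13 with $j=1$ and $\Phi'=\{X\in\mathcal G_2\}$ to three graphs: two disjoint edges, a path with two edges, and a single edge. This gives
$$\mathbb EY^2\le(1+o(1))\big(z^2+q^3e^{-2\mu}+z\big)=(1+o(1))z^2 .$$
Hence $\mathbb P(Y>0)\ge(\mathbb EY)^2/\mathbb EY^2\to1$. So $\operatorname{diam}X>R$ with probability tending to $1$.

### Lower bound from the systole

Let $y$ be a systolic mark. Define $R$ by
$$\mu=(1-\delta)\Lambda\,\frac n{|P_y|}=(1-\delta+o(1))\frac\Lambda{\theta_*}.$$
An edge from $y$ to a mark with the full pattern then contributes exactly $(1-\delta)\Lambda$ to $m$.

Sample $q=\lfloor g^{1-\delta/2}\rfloor$ independent uniform points. Let $Y$ count the isolated ones at distance more than $R$ from $y$, again with $Y=0$ off $\mathcal G_1$. Put $z=qg^{-(1-\delta)}$, which tends to infinity.

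As before, Proposition 14 gives $\mathbb EY\ge(1-o(1))z$. Proposition 13, applied to a path centred at $y$ and to a single edge, gives $\mathbb EY^2\le(1+o(1))(z^2+z)$. So again $\operatorname{diam}X>R$ with probability tending to $1$.

Since $\delta$ is arbitrary, the three bounds show that
$$\operatorname{diam}X-\log\big(4g\Lambda\max(2,1/\theta_*)\big)\to0$$
in probability. This is Theorem 1. ∎

Corollary 2 follows from Theorem 1 and (I3). Corollary 3 follows because, by (I3), the event $\operatorname{sys}X\ge2\operatorname{arsinh}1$ has positive limiting probability.

## References

- [AM25] N. Anantharaman, L. Monk, *Friedman–Ramanujan functions in random hyperbolic geometry and application to spectral gaps II*, arXiv:2502.12268.
- [BCP19] T. Budzinski, N. Curien, B. Petri, *On the minimal diameter of closed hyperbolic surfaces*, arXiv:1909.12283.
- [BF82] B. Bollobás, W. Fernandez de la Vega, *The diameter of random regular graphs*, Combinatorica 2 (1982).
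- [BHY19] R. Bauerschmidt, J. Huang, H.-T. Yau, *Local Kesten–McKay law for random regular graphs*, Comm. Math. Phys. 369 (2019).
- [DS23] B. Dozier, J. Sapir, *Counting geodesics on expander surfaces*, arXiv:2304.07938.
- [EL75] P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in Infinite and Finite Sets (1975).
- [EM93] A. Eskin, C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).
- [GLST21] C. Gilmore, E. Le Masson, T. Sahlsten, J. Thomas, *Short geodesic loops and $L^p$ norms of eigenfunctions on large genus random surfaces*, Geom. Funct. Anal. 31 (2021); arXiv:1912.09961.
- [HMT25] W. Hide, D. Macera, J. Thomas, *Spectral gap with polynomial rate for Weil–Petersson random surfaces*, arXiv:2508.14874.
- [Ja98] S. Janson, *New versions of Suen's correlation inequality*, Random Structures Algorithms 13 (1998).
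- [LW21] M. Lipnowski, A. Wright, *Towards optimal spectral gaps in large genus*, arXiv:2103.07496.
- [Ma20] M. Magee, *Letter to Bram Petri* (2020), mmagee.net/diameter.pdf.
- [Mat13] C. Matheus, *Some quantitative versions of Ratner's mixing estimates*, Bull. Braz. Math. Soc. 44 (2013).
- [Mi13] M. Mirzakhani, *Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus*, J. Differential Geom. 94 (2013).
- [MP19] M. Mirzakhani, B. Petri, *Lengths of closed geodesics on random surfaces of large genus*, Comment. Math. Helv. 94 (2019).
- [MP26] J. Mathien, B. Petri, *A sharper bound on the minimal possible diameter of a closed hyperbolic surface*, arXiv:2605.02686.
- [MT22] L. Monk, J. Thomas, *The tangle-free hypothesis on random hyperbolic surfaces*, Int. Math. Res. Not. (2022).
- [Ra87] M. Ratner, *The rate of mixing for geodesic and horocycle flows*, Ergodic Theory Dynam. Systems 7 (1987).
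- [Wo85] S. Wolpert, *On the Weil–Petersson geometry of the moduli space of curves*, Amer. J. Math. 107 (1985).
- [WX22] Y. Wu, Y. Xue, *Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$*, Geom. Funct. Anal. 32 (2022).
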